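# Resurgence of WKB Solutions by a Gradient Flow on Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that formal WKB solutions of Schrödinger equations on compact Riemann surfaces are resurgent. The Borel transform is a sum of integrals over families of polygonal paths, and one gradient flow on the space of paths continues all these integrals at once. The result is a corrected form of the main theorem of Nikolaev (arXiv:2410.17224). A correction is unavoidable: an explicit example shows that the continuation need not be of log-algebraic type, as that theorem asserts.

**2020 MSC:** 34M60 (primary), 34M30, 34M40, 30F30.

## 0. Introduction

We study the equation
$$\hbar^2\partial_x^2\Psi=Q(x,\hbar)\Psi,\qquad Q=Q_0+\hbar Q_1+\cdots,\tag{0.1}$$
on a compact Riemann surface, where $Q$ is polynomial in $\hbar$ and meromorphic in $x$. The form $\sigma=2\sqrt{Q_0}\,dx$ lives on a double cover, the spectral curve. Choose a regular point $p_0$ of this curve and put $z(p)=\int_{p_0}^p\sigma$. The *formal WKB solution based at* $p_0$ is
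$$\hat\Psi=Q_0^{-1/4}e^{-z/2\hbar}\hat A(p,\hbar),\qquad \hat A=\sum_{n\ge0}A_n(p)\hbar^n,\qquad \hat A(p_0,\hbar)=1 .$$
The series $\hat A$ usually diverges. The problem of resurgence is to continue its Borel transform $\Phi(p,t)$ in $t$ and to control its growth.

**Main Results.** We work under the hypotheses of Nikolaev [N], which allow any genus, simple poles and divergent trajectories. A *period* is the integral of $\sigma$ over an integer chain whose boundary is supported at $p_0$ and over the turning points.

**Theorem 4.1** (summary). *Uniformly for $p$ near $p_0$, the Borel transform converges and admits endless analytic continuation. Each singular value is a period, or a period minus $z(p)$. The series $\hat A$ is Borel summable along every stable or semi-stable regular ray, and laterally summable along every stable or semi-stable Stokes ray. If $\sigma$ has a pole, every branch of $\Phi$ has exponential growth in all but countably many directions.*

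This differs from the statement in [N, §4.1] in two ways.

1. That statement also says that the continuation is of *log-algebraic type*, with singular values given by paths from $p$ to a turning point. **Both assertions are false** (Proposition 4.5), so the theorem cannot be proved as stated. We do not retain the description of Stokes rays and jumps drawn from them.
2. The definition of exponential type in [N] also covers paths that follow a Stokes ray for ever and pass its singularities on varying sides. None of the six propositions into which [N] divides its theorem asserts growth along these paths, and we neither prove nor refute it. We bound such branches only in generic directions, and only when $\sigma$ has a pole.

**Context.** The problem goes back to Voros [V] and Écalle [E1]. Expansions in iterated integrals appear in Écalle's weighted products [E2] and in the approach of Shatalov and Sternin. For the latter, Getmanenko [G] continued the individual terms over part of the expected surface and left convergence open. Getmanenko and Tamarkin [GT] obtained continuation in a cone of directions by sheaf theory. Summability along regular rays is known from [DLS, Ne, N2] and unpublished work of Koike and Schäfke; see [I].

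The only general proof of endless continuation we know to have been proposed is that of [N]. Its §4.5 treats the convolution of two functions on a covering surface as a holomorphic function on the same surface. But convolution adds singular values: the convolution square of $1/(1-t)$ is $-2\log(1-t)/(2-t)$. Convolution is also the subject of the recent preprint [C], whose text we have not been able to consult.

The closest method is that of Sauzin [Sa] and Kamimoto–Sauzin [KS]. From them we take the idea of deforming integration simplices by a vector field and bounding the Jacobians. Lifting paths by a normalised gradient under a Palais–Smale type condition is also classical [R]. What is new here is the choice of gradient, together with Lemma 2.2.

**Narrative outline of the proof.** Iterating a linear integral equation writes $\Phi(p,t)$ as a sum over $n$ of integrals over polygons with $2n$ sides, whose even-numbered sides add up to $t$. The domains have volume at most $C^n/(n-1)!$. To continue in $t$, we must move the polygons without touching a turning point, and with a Lipschitz constant independent of $n$.

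We move them along the Sobolev gradient of $t$. By Cauchy–Schwarz, the homology coordinates of the even sides change at most a constant times as fast as $t$. Hence only finitely many periods are within reach of a path of given length. A telescoping identity shows that the gradient can be small only near one of them. This argument uses no convolution estimates, no groupoids and no classification of trajectories.

## 1. Elements of Resurgence

The *Borel transform* of $\hat F=\sum a_n\hbar^n$ is $\sum a_{n+1}t^n/n!$. It turns multiplication by $\hbar$ into integration from $0$, written $\partial_t^{-1}$. Paths in the $t$-plane are Lipschitz.

**Definition 1.1** ([CNP, KS]). A germ at $0$ admits *endless analytic continuation* if, for every $L$, there is a finite set such that the germ continues along every path from $0$ of length at most $L$ that subsequently avoids this set.

The variant in [N] asks that the Riemann surface of the germ have only isolated singularities. We shall prove both.

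Put $k=1/\hbar$. A function $F$ has the *Gevrey expansion* $\hat F$ on a set if $|F-\sum_{j<n}a_j\hbar^j|\le C^{n+1}n!\,|\hbar|^n$ there for all $n$. We use the following standard facts [LR, So], which hold uniformly in parameters.

* Gevrey expansions are preserved by sums, products, exponentials and inversion of units. A function has Gevrey expansion $0$ exactly when it is $O(e^{-c|k|})$ for some $c>0$.
* Let $V=\{\operatorname{Re}k\ge K,\ \operatorname{Im}k\le0\}$. If the Borel transform $\Phi$ converges and $t_1=(1+i)\kappa$ with $\kappa>0$ small, then $F_*=a_0+\int_0^{t_1}e^{-kt}\Phi\,dt$ has Gevrey expansion $\hat F$ on $V$.
* (Nevanlinna–Sokal.) If $\Phi$ continues with exponential growth to a halfstrip around $\mathbb R_+$, its Borel sum $a_0+\int_0^\infty e^{-kt}\Phi\,dt$ is the unique holomorphic function with Gevrey expansion $\hat F$ on a halfplane $\operatorname{Re}k\ge K$.

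For Stokes rays we need a one-sided converse of the last fact.

**Lemma 1.2.** *Let $F$ be holomorphic for $\operatorname{Re}k\ge K$, with Gevrey expansion $\hat F$ on $V$. There is $c>0$, depending only on the Gevrey constant, with the following property. If $0\le y<c$ and $|F|\le Ce^{y\operatorname{Im}k}$ for $\operatorname{Im}k\ge0$, then $\Phi$ continues to $\{\operatorname{Re}t>0,\ y<\operatorname{Im}t<c\}$ and is $O(e^{K\operatorname{Re}t})$ on closed substrips.*

*Proof.* We may assume $a_0=0$. Choose $c<\kappa$ with $F-F_*=O(e^{-c|k|})$ on $V$. For $y<\operatorname{Im}t<c$ and $t\notin[0,t_1]$, define a holomorphic function $Y$ by
$$2\pi i\,Y(t)=\int_K^{K+i\infty}e^{kt}F\,dk+\int_{K-i\infty}^Ke^{kt}(F-F_*)\,dk+\int_0^{t_1}\frac{e^{K(t-s)}}{t-s}\Phi(s)\,ds .$$
The $K$-derivatives of the three terms are $e^{Kt}$ times $-F(K)$, $(F-F_*)(K)$ and $F_*(K)$. So $Y$ is unchanged when $K$ increases. Letting $K\to\infty$ shows that $Y=0$ for $\operatorname{Re}t<0$, and hence everywhere to the left of $[0,t_1]$. By the jump formula for Cauchy integrals, $Y$ continues $\Phi$ to the right of this segment. The formula gives the bound. ∎

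## 2. The Geometry of Paths on the Spectral Curve

### 2.1. Flat coordinates and periods

Let $\phi_0=Q_0\,dx^2$ have simple zeros. Let $\Sigma$ be the component of its compact spectral curve containing $p_0$, with the poles of $\sigma$ removed. The *transition points* are the points over the zeros and simple poles of $\phi_0$, and $M\subset\Sigma$ is their complement.

Local primitives of $\sigma$ are *flat coordinates* on $M$. The metric $|\sigma|$ on $\Sigma$ is complete, with cone angle $6\pi$ or $2\pi$ at the transition points. Let $d$ be the distance to the set of transition points, truncated at $1$.

A star-shaped set in $\mathbb C$ *lifts* if the inverse of the coordinate $z$ continues over it as a map to $M$. A ray $\alpha$ is *regular* if $e^{i\alpha}\mathbb R_+$ lifts, and is a *Stokes ray* otherwise. It is *stable* if all other nearby rays are regular. It is *semi-stable* if the union of a disc about $0$ with two thin open halfstrips, adjoining the ray on either side, lifts. Stable rays are semi-stable.

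Let $S$ consist of $p_0$ and the transition points. Represent a basis of $H^1(\Sigma,S;\mathbb Z)$ by smooth maps $\theta_1,\dots,\theta_b:\Sigma\to\mathbb R/\mathbb Z$. Choose them to vanish near $S$, and to be integer multiples of $(\arg y)/2\pi$ in a local coordinate $y$ at each pole. Let $Z=(Z_j)$ be the periods of $\sigma$ on the dual basis. Then $\sigma-\sum Z_j\,d\theta_j$ integrates to zero on all relative cycles, so
$$\sigma=dh+\sum Z_j\,d\theta_j,\qquad h|_S=0 .\tag{2.1}$$
Choose a smooth $\rho:\Sigma\to[0,1]$ that vanishes near $S$ and equals $1$ outside a small neighbourhood of $S$ on which all $\theta_j$ vanish. Put
$$\chi=\big((1-\rho)\operatorname{Re}h,\ (1-\rho)\operatorname{Im}h,\ \rho\big):\Sigma\to\mathbb R^3 .$$

The flat derivatives of $h,\theta_j,\chi$ of each positive order are bounded on $M$. Near $S$ this holds because $dh=\sigma$. Near a pole it holds because $(dy/y)/\sigma$ and the vector field $\partial_z$ are holomorphic in $y$. Moreover, $\chi$ is bounded and $|\chi|\le C\operatorname{dist}(\cdot,S)$.

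Fix $\epsilon_0<1$ such that the closed disc $|z|\le2\epsilon_0$ embeds in $M$ and all $\theta_j$ vanish on it. Thus $h=z$ there. Put $U=\{|z|<\epsilon_0\}$.

### 2.2. The gradient flow

Fix $p\in U$, with coordinate $z$, and an integer $n\ge1$. *Constants $C,c$ never depend on $n$ or $p$.*

Let $W$ be the Banach algebra of absolutely continuous functions on $[0,2n]$, with norm $\|f\|=\sup|f|+\int|df|$. With $E=\bigcup_{i=1}^n[2i-1,2i]$, put
$$\langle f\rangle=\int_Edf=\sum_{j=1}^{2n}(-1)^jf(j),\qquad f_E(s)=\int_{E\cap[0,s]}df .$$
Both operations have norm at most $2$.

Let $\mathcal P$ be the set of $\gamma\in W$ with $\gamma(0)=z$ that lift to a path in $M$ from $p$. It is open in this affine space. Functions on $M$ are evaluated on the lift, and $\theta_j(\gamma)$ denotes the real determination starting at $0$. Let $r(s)=\int_0^s|d\gamma|$ be arclength, and $\ell=r(2n)$. Define
$$T=\langle\gamma\rangle,\qquad H=\langle h(\gamma)\rangle,\qquad P_j=\langle\theta_j(\gamma)\rangle .$$
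By (2.1), $T=H+Z\cdot P$. We measure $P$ and $(H,P)$ in the maximum norm.

Let $\mathcal H$ be the Hilbert space of $g:[0,\infty)\to\mathbb R^3$ with $g(0)=0$ and $|g|_{\mathcal H}^2=\int(|g|^2+|g'|^2)<\infty$. Its reproducing kernel is $e^{-\max(r,r')}\sinh\min(r,r')$, and $\sup|g|\le|g|_{\mathcal H}$. Let $\eta\in\mathcal H$ represent the functional $g\mapsto\langle\chi(\gamma)\cdot g(r)\rangle$, and let $N=|\eta|_{\mathcal H}$. Then
$$|\langle\chi(\gamma)\cdot g(r)\rangle|\le N|g|_{\mathcal H},\tag{2.2}$$
also for complex $g$. Where $N>0$, define the real-valued function
$$\xi(\gamma)=N^{-2}\,\chi(\gamma)\cdot\eta(r)\in W .$$
It vanishes at $s=0$ and satisfies $\langle\xi\rangle=1$.

**Lemma 2.1.** *The map $\xi$ is locally Lipschitz on $\{N>0\}$. Its norm and local Lipschitz constant are bounded in terms of $\ell$ and $1/N$ alone.*

*Proof.* Put $f=\chi(\gamma)\sinh r$ and $g=\chi(\gamma)e^{-r}$. The reproducing kernel gives
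$$\eta(r)=e^{-r}f_E+(\langle g\rangle-g_E)\sinh r,\qquad N^2=\langle\chi(\gamma)\cdot\eta(r)\rangle .$$
The map $\gamma\mapsto r$ is $2$-Lipschitz in $W$. The map $\gamma\mapsto\chi(\gamma)$ is locally $C(1+\ell)$-Lipschitz, since $\chi$ has bounded first and second derivatives. The remaining operations are products and exponentials in a Banach algebra, bounded linear maps, and division by $N^2$. ∎

**Lemma 2.2** (key estimates). *Let $e$ be the distance from $(H,P)$ to $\{0,-z\}\times\mathbb Z^b$.*

1. *For $v\in\mathbb C$, the derivative of $P$ in the direction $v\xi$ has norm at most $C_0|v|$, where $C_0$ depends only on the $\theta_j$.*
2. *We have $N\sqrt{1+\ell}\ge c\min(1,e)^2$.*

*Proof.* (1) Along $\gamma$, the function $a=d\theta_j(v)$ and its arclength derivative are bounded by $C|v|$. Extend it by a constant for $r\ge\ell$. By (2.2), the derivative of $P_j$ satisfies
$$|\langle a\xi\rangle|=N^{-2}|\langle\chi\cdot a\eta\rangle|\le N^{-1}|a\eta|_{\mathcal H}\le C_0|v| .$$

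(2) Suppose that $g$ vanishes at $s=0$ and satisfies $|g|\le C$ and $|dg|\le C\,dr$. Regard it as a function of $r$, extended by $g(\ell)e^{\ell-r}$. Then (2.2) gives
$$|\langle\chi\cdot g\rangle|\le CN\sqrt{1+\ell}.\tag{2.3}$$
For $f\in W$ and any smooth function $\Theta$ we have
$$\Theta(\langle f\rangle)-\Theta(0)=\big\langle\Theta(f_E)-\Theta(f_E-f)\big\rangle .\tag{2.4}$$
Indeed, $f_E-f$ is constant on each component of $E$, and $f_E$ is constant on each component of the complement. Write $\varphi$ for the function in brackets on the right. We apply this identity twice.

First take $f=\theta_j(\gamma)$ and $\Theta(v)=e^{2\pi iv}$. Then $\varphi$ vanishes at $s=0$ and wherever $\rho\ne1$. So $\varphi=\chi\cdot(0,0,\varphi)$, and (2.3) bounds $|e^{2\pi iP_j}-1|$.

Next take $f=h(\gamma)$ and $\Theta(v)=v(v+z)/\mu(v)$. Here $\mu$ is smooth and positive, equal to $1$ for $|v|\le1$ and to $|v|^2$ for $|v|\ge2$, so that $\Theta$ and its derivatives are bounded. We have
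$$\varphi=\chi\cdot(g_1,g_2,\varphi),\qquad (g_1,g_2)=\int_0^1\nabla\Theta(f_E-uf)\,du,$$
where $\nabla$ is the gradient in the two real coordinates. All three components vanish at $s=0$, because $\Theta(0)=\Theta(-z)=0$ and $\int_0^1(z-2uz)\,du=0$. So (2.3) bounds $|\Theta(H)|$.

By the definition of $e$, one of the quantities just bounded is at least $c\min(1,e)^2$. ∎

**Definition 2.3.** Let $t(\tau)$ be a path in $\mathbb C$. For each $n$, consider a set of paths $\gamma\in\mathcal P$ with $T(\gamma)=t(0)$. A *controlled deformation* of these sets along $t$ is a continuous family of maps $\gamma\mapsto\gamma^\tau\in\mathcal P$, with $\gamma^0=\gamma$, such that:

* (a) $T(\gamma^\tau)=t(\tau)$;
* (b) constant pieces of $\gamma$ stay constant, and points of $\gamma$ at $p_0$ do not move;
* (c) $\ell$, $1/N$ and $\sup 1/d$ on $\gamma^\tau$, and the local Lipschitz constant of $\gamma\mapsto\gamma^\tau$, are bounded independently of $\gamma$, $\tau$ and $n$.

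**Proposition 2.4** (path lifting). *Let $\gamma\in\mathcal P$. Let $t(\tau)$ be a path from $T(\gamma)$ of length at most $L$ that stays at distance at least $\delta>0$ from the points*
$$Z\cdot m,\quad Z\cdot m-z\qquad\big(m\in\mathbb Z^b,\ |m-P(\gamma)|\le C_0L+\tfrac1{10}\big).$$
*Then the equation $\partial_\tau\gamma^\tau=\dot t(\tau)\,\xi(\gamma^\tau)$ has a solution from $\gamma$ along the whole path. It satisfies (a)–(c), with bounds depending only on $L$, $\delta$ and the initial $\ell$ and $\sup1/d$. It is locally Lipschitz in $\dot t\in L^1$, with a bound of the same kind.*

*Proof.* Parametrise $t$ by arclength. We estimate the solution for as long as it exists. Property (a) follows from $\langle\xi\rangle=1$.

By Lemma 2.2(1), $P$ moves by at most $C_0L$. If $e<1/10$, the lattice point nearest to $P$ is therefore one of the listed $m$, and $T=H+Z\cdot P$ gives $\delta\le Ce$. So $e$ is bounded below, also at $\tau=0$, and Lemma 2.2(2) gives $1/N\le C\sqrt{1+\ell}$. Consequently
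$$\int|d\xi|\le CN^{-2}\int_0^\ell(|\eta|+|\eta'|)\,dr\le C\sqrt\ell/N\le C(1+\ell).$$
Gronwall's inequality bounds $\ell$, and hence $1/N$.

Next, $|\xi|\le|\chi|/N\le C\operatorname{dist}(\cdot,S)$. So points at $p_0$ stay fixed, and $d$ decreases at most exponentially. Also, $\eta$ is a sum of $2n$ Lipschitz kernel terms, so $|d\xi|\le Cn|d\gamma|$. By Gronwall's inequality, a piece of length zero keeps length zero. This proves (b).

By Lemma 2.1 the solution has bounded speed in $W$, so it has a limit at the end of any interval of existence. The limit lifts to the complete set $\{d\ge c\}$ and has $N>0$. The solution therefore continues. The Lipschitz bounds follow from Lemma 2.1 and Gronwall's inequality. ∎

## 3. The WKB Solution as a Sum over Polygons

### 3.1. The equation in a flat coordinate

The unknown in (0.1) is a $(-\frac12)$-differential. Under a change of coordinate $x=x(z)$, the potential becomes $Q\dot x^2-\frac{\hbar^2}2\{x;z\}$, where $\{x;z\}$ is the Schwarzian derivative.

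**Assumption 3.1** (as in [N]). The zeros of $\phi_0$ are simple. Every pole of any $Q_j$ is a pole of $Q_0$ of at least the same order.

In flat coordinates the potential is $\frac14+\hbar q$, where $q=\sum q_j\hbar^j$ is a polynomial whose coefficients are holomorphic functions on $M$. Thus $\hat A$ is the unique formal solution of
$$\hbar A''-A'=qA,\qquad A(0)=1 .\tag{3.1}$$

Where $Q_0$ has order $-m$ in $x$, we have $\{x;z\}=O(|x|^{m-2})$. The ratios $Q_j/Q_0$ are bounded at poles. At zeros they are $O(|x|^{-1})=O(d^{-2/3})$. Hence
$$|q|\le C\big(d^{-2/3}+|\hbar|\,d^{-2}\big)\qquad(|\hbar|\le1).\tag{3.2}$$
In particular, the $q_j$ are bounded wherever $d$ is bounded below.

### 3.2. The expansion

Let $Jg=\sum_{j\ge0}\hbar^{j+1}g^{(j)}$, the formal expansion of $\int_0^\infty e^{-s/\hbar}g(z+s)\,ds$. Consider the equation
$$A(z)=1-\int_0^zqA-J(qA)(z)+J(qA)(0).\tag{3.3}$$
Each of the three operators raises the total degree in $\mathbb C[[z,\hbar]]$, so iteration solves it. Since $\hbar(Jg)'=Jg-\hbar g$, the solution satisfies $\hbar A'=-J(qA)$, and then (3.1). It is therefore $\hat A$.

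Label the three operators $\mathsf B$ (back), $\mathsf F$ (forward) and $\mathsf R$ (restart). The iterates are indexed by words $w=w_1\cdots w_n$. The words in $\mathsf B$ alone sum to $\exp(-\int_0^zq)$, whose Borel transform $\Phi_0$ is entire of exponential type in $t$.

For any other word, let $l$ be the last index with $w_l\neq\mathsf B$. Put
$$D_w=\Big\{\lambda\in[0,1]^n:\ \sum_{w_i\ne\mathsf B}\lambda_i=1\Big\},$$
with coordinates $(\lambda_i)_{i\ne l}$. Starting from $z_0=z$, define
$$z_i=\lambda_iz_{i-1}\ \ (w_i=\mathsf B),\qquad z_i=z_{i-1}+\lambda_it\ \ (w_i=\mathsf F),\qquad z_i=\lambda_it\ \ (w_i=\mathsf R).$$
The matrix $(\partial z_i/\partial\lambda_j)_{i,j\ne l}$ is triangular. Its diagonal entries are $c_i=z_{i-1}$ if $w_i=\mathsf B$, and $c_i=t$ otherwise. By Dirichlet's integral, the Borel transform restricts the Laplace variables of the operators $J$ to the simplex on which their sum is $t$. Therefore, as formal series in $(z,t)$,
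$$\Phi=\Phi_0+\sum_{w,\mathbf j}\pm\,\partial_t^{-(j_1+\dots+j_n)}I_{w,\mathbf j},\qquad I_{w,\mathbf j}=\int_{D_w}\prod_{i=1}^nq_{j_i}(z_i)\bigwedge_{i\ne l}dz_i .\tag{3.4}$$
There are at most $C^n$ terms with words of length $n$. Along a path of length $L$, any power of $\partial_t^{-1}$ increases the supremum norm by a factor of at most $e^L$.

Join the points $z_i=\gamma_\lambda(2i)$ by a polygon $\gamma_\lambda\in W$. Its intermediate vertex $\gamma_\lambda(2i-1)$ is $z_i$, $z_{i-1}$ or $0$, according as $w_i$ is $\mathsf B$, $\mathsf F$ or $\mathsf R$. Then $\langle\gamma_\lambda\rangle=t$, and the polygon lies in the parallelogram spanned by $z$ and $t$.

**Lemma 3.2.** *We have $\ell(\gamma_\lambda)\le|z|+2|t|$ and $\|\partial\gamma_\lambda/\partial\lambda_i\|\le8|c_i|$. Moreover,*
$$\int_{D_w}\prod_{i\ne l}|c_i|\,d\lambda\le\frac{(2|z|+2|t|)^{n-1}}{(n-1)!}.$$

*Proof.* The even sides have total length $|t|$. The odd sides move radially towards $0$, so their total length is at most $|z|+|t|$.

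If all the $\lambda_i$ are treated as independent, $\partial\gamma_\lambda/\partial\lambda_i$ is $c_i$ times a nonnegative function that rises from $0$ to $1$ and is then nonincreasing. Eliminating $\lambda_l$ adds at most one more such term. This gives the second bound.

For the integral, replace $z,t$ by their moduli, which can only increase the $|c_i|$. Suppose there are $m$ letters $\mathsf B$. Use the lengths $z_{i-1}-z_i$ of these steps as variables in place of their $\lambda_i$. They are nonnegative with sum at most $z+t$. The integral is thus at most
$$\frac{(z+t)^m}{m!}\cdot\frac{t^{\,n-1-m}}{(n-1-m)!},$$
which gives the claim. ∎

**Proposition 3.3** (the principal sheet). *Let $\Omega\ni0$ be a convex domain that lifts into $\{d\ge\delta\}$. Then $\Phi$ is holomorphic on $\{z,\,t,\,z+t\in\Omega\}$ and satisfies $|\Phi|\le Ke^{K(|z|+|t|)}$ there. The constant $K$ depends only on $\delta$ and the equation.*

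*Proof.* The parallelogram lies in $\Omega$. By Lemma 3.2, $|I_{w,\mathbf j}|\le C^n(|z|+|t|)^{n-1}/(n-1)!$. Cauchy's inequalities on $|\hbar|=1$ give $|\Phi_0|\le e^{C|z|+|t|}$. Now sum (3.4). ∎

## 4. Resurgence of WKB Solutions

### 4.1. Main Results

Define the finite sets
$$\Xi_L(p)=\{Z\cdot m,\ Z\cdot m-z(p)\ :\ m\in\mathbb Z^b,\ |m|\le C_0L+1\}.$$

**Theorem 4.1** (resurgence of WKB solutions). *Under Assumption 3.1, the following hold for every regular base point $p_0$.*

1. **Convergence.** *The series $\Phi(p,t)$ converges near $t=0$, uniformly for $p\in U$.*
2. **Endless continuation.** *For $p\in U$, the germ $\Phi(p,\cdot)$ continues along every path from $0$ of length at most $L$ that subsequently avoids $\Xi_L(p)$. The continuation is locally holomorphic in $(p,t)$. The Riemann surface of $\Phi(p,\cdot)$ has only isolated singularities.*
3. **Regular rays.** *Uniformly for $p$ near $p_0$, $\Phi$ has exponential growth in a halfstrip around any given semi-stable regular ray. The same holds in the sector over any given closed subarc of an open arc of regular rays. The Borel sums solve (3.1) and are determined by their Gevrey expansions.*
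4. **Stokes rays.** *If $\alpha$ is a semi-stable Stokes ray, then $\hat A$ is laterally Borel summable on both sides. Precisely, for some $c>0$ and uniformly for $p$ near $p_0$, $\Phi$ has exponential growth on closed substrips of $e^{i\alpha}\{\operatorname{Re}t>0,\ |z(p)|<\pm\operatorname{Im}t<c\}$.*
5. **Other sheets.** *Suppose that $\sigma$ has a pole. Then all but countably many rays $\alpha$ are semi-stable and regular, and have the following property: $\Phi$ has exponential growth along every path that avoids all the $\Xi_L(p)$ after leaving $0$ and ends in a halfline of direction $\alpha$.*

Part (1) is Proposition 3.3 for a disc. We prove (2) in §4.2 and (3)–(5) in §4.3.

### 4.2. Endless Analytic Continuation

Fix $|t_*|<\epsilon_0$, and consider the polygons $\gamma_\lambda$ with $t=t_*$. They lie in the disc where the $\theta_j$ vanish, so they all have $P=0$.

**Lemma 4.2.** *If these polygons admit a controlled deformation along a path from $t_*$, then $\Phi(p,\cdot)$ continues along that path. The continuation is bounded on discs of fixed radius about its points. The bound and the radius depend only on the length of the path and the bound in (c).*

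*Proof.* Fix $w$ and $\mathbf j$. For $|t-t(\tau)|<c$, the paths
$$\tilde\gamma_\lambda=\gamma_\lambda^\tau+(t-t(\tau))\,\xi(\gamma^\tau_\lambda)$$
lift to $M$ with $d$ bounded below. They have $T=t$ and retain property (b). Define $I^\tau(t)$ by the integral in (3.4), with $z_i=\tilde\gamma_\lambda(2i)$. These $z_i$ are Lipschitz in $\lambda$ and affine in $t$, so $I^\tau$ is holomorphic.

*The germs $I^\tau$ continue $I_{w,\mathbf j}$.* By (b), $T$ remains the same affine function of $(z_1,\dots,z_n)$, namely
$$T=\sum_{w_i=\mathsf F}(z_i-z_{i-1})+\sum_{w_i=\mathsf R}z_i .$$
Let $\tilde M$ be the universal cover of $M$. The integrand is a holomorphic form of top degree on the hypersurface $\{T=t\}\subset\tilde M^n$, so it is closed. Again by (b), each face of $D_w$ stays in a fixed hyperplane $z_i=0$ or $z_i=z_{i-1}$. That hyperplane is transverse to $\{T=t\}$, so the form vanishes on their intersection.

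For nearby $\tau,\tau'$ and the same $t$, linear interpolation joins the two chains and respects all these affine conditions. Stokes' theorem gives $I^\tau=I^{\tau'}$ near $t(\tau)$. In the same way, $I^0=I_{w,\mathbf j}$ near $t_*$.

*The sum converges.* In the matrix $(\partial z_i/\partial\lambda_j)_{i,j\ne l}$, replace each row after the first by its difference with the preceding row. By (c) and Lemma 2.1, column $j$ then has $\ell^1$-norm at most $C\|\partial\gamma_\lambda/\partial\lambda_j\|$. By Hadamard's inequality and Lemma 3.2, the determinant is at most $C^n\prod_{j\neq l}|c_j|$, where the $c_j$ belong to the original polygon. The $q_j$ are bounded on the deformed paths. Hence
$$|I^\tau|\le C^n/(n-1)!,$$
and (3.4) converges uniformly on all the discs. ∎

*Proof of Theorem 4.1(2).* Given the path, choose $t_*$ on it just after the origin. The rest of the path has positive distance from $\Xi_L(p)$. Proposition 2.4 gives a controlled deformation, and Lemma 4.2 gives the continuation.

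The bounds are uniform when $p$ varies slightly. Successive Taylor expansions along the path therefore converge uniformly in $p$, which proves joint holomorphy. The assertion about isolated singularities is the next proposition. ∎

**Proposition 4.3.** *The Riemann surface of $\Phi(p,\cdot)$ has only isolated singularities.*

*Proof.* We may assume $z\ne0$, since $\Phi(p_0,\cdot)=0$. Fix $\epsilon<|z|/2$ with $5C_0\epsilon\le1/10$. Continue $\Phi$ as above to a point $t_1$, along a path of length at most $L$. Let $D$ be the disc of radius $\epsilon$ about $t_1$. We claim that this branch continues along every path $\beta(u)$ in $D\setminus\Xi_L(p)$, however long.

For $|m|\le C_0L+1$, at most one of $Z\cdot m$ and $Z\cdot m-z$ lies in $D$. If neither does, let $\beta_m^u$ be the segment $[t_1,\beta(u)]$. If one does, call it $\omega$. Then let $\beta^u_m$ go radially from $t_1$ to a small fixed circle about $\omega$, turn through the same angle as $\beta|_{[0,u]}$, and go radially to $\beta(u)$. For a small enough circle, all these paths have length less than $5\epsilon$.

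Now move each deformed polygon by Proposition 2.4 along a path that depends on its $P$. Use $\beta_m^u$ if $|P-m|\le1/5$. Use the segment if $P$ is at least $1/4$ from the lattice. In between, interpolate the two paths linearly in $|P-m|$. The proposition applies in each case, because it only concerns those $m$ with $|P-m|\le1/5$.

For $u=0$ the paths retrace themselves, so the resulting map is the identity. Also, $P$ is locally $C(1+\ell)$-Lipschitz. As $u$ varies we therefore obtain a controlled deformation along $\beta$, and Lemma 4.2 proves the claim.

The radius $\epsilon$ does not depend on the branch, and the branches considered are dense in the Riemann surface. So each component over a disc of radius $\epsilon/3$ is a covering away from finitely many points of the disc. Every singularity thus has a neighbourhood that covers a punctured disc, and is isolated. ∎

### 4.3. Exponential Type and Borel Resummation

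Rotating $z$ and $\hbar$ together, we may take $\alpha=0$.

*Proof of Theorem 4.1(3).* Divide the arc, if there is one, into pieces shorter than $\pi$. For small $\epsilon$, the $2\epsilon$-neighbourhood of the ray or closed sector lifts. The $\epsilon$-neighbourhood is convex and has $d\ge\epsilon$, so Proposition 3.3 gives the exponential bound. The Laplace transform carries the Borel transform of (3.1) back to (3.1). Uniqueness is the Nevanlinna–Sokal theorem. ∎

*Proof of Theorem 4.1(4).* We treat the upper side, the lower one being symmetric. Choose $\epsilon$ so that the union of $\{|z|<4\epsilon\}$ and $\{\operatorname{Re}z>0,\ 0<\operatorname{Im}z<2\epsilon\}$ lifts. Let $B$ be the square $|\operatorname{Re}z|,|\operatorname{Im}z|\le\epsilon$. We construct a solution on $B$ to which Lemma 1.2 applies.

With $v=\hbar A'$ and $u=A-v$, equation (3.1) becomes
$$u'=-q(u+v),\qquad v'=kv+q(u+v).\tag{4.1}$$
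In terms of $f=v/u$, this reads
$$f'=kf+q(1+f)^2,\qquad A=\frac{1+f(z)}{1+f(0)}\exp\Big(-\int_0^zq(1+f)\Big).\tag{4.2}$$

*Step 1: a solution for $\operatorname{Re}k\ge K$.* Let $\operatorname{Re}z\ge-\epsilon$ and $R/|k|\le\operatorname{Im}z\le\epsilon$. A unit segment of $z+\mathbb R_+$ passes near transition points a bounded number of times. On each passage, $d(z+s)\ge\max(|s-s_*|,\operatorname{Im}z)$ for some $s_*$. So (3.2) gives
$$\int_0^\infty|e^{-ks}q(z+s)|\,ds\le C(K^{-1/3}+R^{-1})\le\tfrac18$$
for large $R$ and $K$. Fix such an $R$. The map
$$f\longmapsto-\int_0^\infty e^{-ks}\big(q(1+f)^2\big)(z+s)\,ds$$
is then a contraction on holomorphic functions with $|f|\le1$. Its fixed point solves the first equation of (4.2) and is holomorphic in $k$.

Since $q$ is bounded on $B+[0,\epsilon]$, the fixed point is $O(K^{-1}+e^{-K\epsilon})$ within $B$. Continue it down the remaining distance $R/|k|$ to the real axis. Gronwall's inequality costs a factor $e^R$, so for large $K$ we have $|f|\le\frac12$ on the closed upper half of $B$. There $u$, $v$, $A$ and $1/A$ are bounded. Continuing downwards by (4.1) gives
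$$|A|\le Ce^{|z|\operatorname{Im}k}\qquad(z\in B,\ \operatorname{Im}k\ge0).$$

*Step 2: its expansion on $V$.* The formal solution $\hat f=\hbar\hat A'/(\hat A-\hbar\hat A')$ does not depend on the base point. By Proposition 3.3, its Borel transform converges uniformly on $\{d\ge\epsilon/2\}$. The truncated Laplace integral $f_*$ of §1 therefore solves the first equation of (4.2) on $V$ up to $O(e^{-c|k|})$. As long as $f$ is bounded,
$$(f-f_*)'=(k+O(1))(f-f_*)+O(e^{-c|k|}).$$
Integrate this from $+\infty$ along $\operatorname{Im}z=\epsilon$, and then vertically down through $B$. The first propagator decays because $\operatorname{Re}k\ge K$. The second is bounded because $\operatorname{Im}k\le0$. Thus $f-f_*=O(e^{-c|k|})$ on $B$, an estimate that also keeps $f$ bounded during the descent.

By (4.2), $A$ has Gevrey expansion $\hat A$ on $V$, uniformly on $B$. Apply Lemma 1.2 with $y=|z|$. ∎

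*Remark.* The lateral statement in [N] concerns a path from $p_0$ to a point $p_*$, along which $\alpha$ is semi-stable and regular until it becomes a semi-stable Stokes ray at $p_*$. This case follows too. Subdivide the path finely and indicate base points by subscripts, so that
$$\hat A_{p_0}(p_*)=\hat A_{p_0}(p_1)\cdots\hat A_{p_{m-1}}(p_m)\big/\hat A_{p_*}(p_m).$$
Say $p_m$ lies above $p_*$. By part (3) and the two steps above, each factor is the Gevrey expansion on $V$ of a bounded function on a halfplane. Lemma 1.2 applies with $y=0$.

*Proof of Theorem 4.1(5).* Exclude the countably many directions of nonzero periods. Then no horizontal trajectory joins two points of $S$, equal or distinct. We use the classical structure theorem ([St]; [BS, Lemma 3.1 and §3.5]): when there is a pole and no such connection, the trajectories through $S$ cut $\Sigma$ into finitely many horizontal strips and halfplanes, with one point of $S$ on each boundary line. In particular, the ray is semi-stable and regular.

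On each piece put $\nu=\operatorname{Re}z-a(\operatorname{Im}z)$. Here $a$ is smooth, constant on halfplanes and near the edges of strips, and chosen so that $\nu=0$ on $S$. This defines a smooth function on $M$ with bounded derivatives and horizontal derivative $1$. Near $S$ it equals $\operatorname{Re}h$.

Deform the polygons along the given path by Proposition 2.4. On the final halfline $\dot t=1$, and $\xi$ is real, so $\partial_\tau\langle\nu(\gamma^\tau)\rangle=\langle\xi\rangle=1$. Also $|\langle e^{-r}\nu\rangle|\le C$, because $|\nu|\le C(1+r)$. Hence at some point $t_2$ of the halfline, independent of $n$ and $\lambda$, the function
$$\xi_1=(1-e^{-r})\,\nu(\gamma)$$
satisfies $\langle\xi_1\rangle\ge1$.

From $t_2$ onwards use the paths $\gamma+(t-t_2)\xi_1/\langle\xi_1\rangle$. They satisfy (a) and (b). For real $t-t_2\ge0$, each point moves horizontally so that $|\nu|$ does not decrease. Near a transition point $d^2=\nu^2+(\operatorname{Im}h)^2$, so $d$ stays bounded below. This remains true for $t$ in a thin halfstrip.

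The Lipschitz constant is now at most $C(1+|t|)$. The proof of Lemma 4.2 gives the continuation and the bound $|I_{w,\mathbf j}|\le C^n(1+|t|)^{n-1}/(n-1)!$. Summing (3.4) gives exponential growth. ∎

This completes the proof of Theorem 4.1.

### 4.4. Failure of Log-Algebraic Type

In [N], a germ has a continuation of *log-algebraic type* if there are

* a Riemann surface $\varpi:X'\to\mathbb C$ whose only singularities are critical points of $\varpi$, and
* a closed discrete set $\Gamma'\subset X'$,

such that the germ, lifted to a regular point over $0$, continues along every path in $X'\setminus\Gamma'$.

We need the simplest case of Écalle's alien derivatives. For $F=\sum a_n\hbar^n$ write $\check F=\sum a_nt^n/n!$. This is a primitive of the Borel transform, and the transform of $FG$ is $\partial_t(\check F*\check G)$. Let $\omega\ne0$, and let $\equiv$ mean equality modulo germs holomorphic at $\omega$. We write $\Delta_\omega F=B$ if $\check F$ continues along $[0,\omega)$, $\check B$ converges, and
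$$\check F(t)\equiv\check B(t-\omega)\log(t-\omega).$$

**Lemma 4.4.** *The series on which $\Delta_\omega$ is defined form a ring on which $\Delta_\omega$ obeys the Leibniz rule. If $F$ is in this ring and $a_0\ne0$, then so is $1/F$.*

*Proof.* Fix $t_1$ just before $\omega$. If $\check F$ and $\check G$ continue along $[0,\omega)$, then
$$\check F*\check G\equiv\int_{t_1}^t\check F(t-u)\check G(u)\,du+\int_{t_1}^t\check G(t-u)\check F(u)\,du .$$
Moving the lower limit to $\omega$ and rescaling $u-\omega$ by $t-\omega$ also gives
$$\int_{t_1}^t\check F(t-u)\check B(u-\omega)\log(u-\omega)\,du\equiv(\check F*\check B)(t-\omega)\log(t-\omega).$$
Differentiating proves the Leibniz rule.

For $G=1/F$, the function $\check G$ solves a linear Volterra equation, so it continues along $[0,\omega)$. Put $B=-G^2\Delta_\omega F$ and $Y=\check G-\check B(t-\omega)\log(t-\omega)$. Since $\check F*\check G=t$, the two formulas give $\int_{t_1}^t\check F(t-u)Y(u)\,du\equiv0$. The derivative of this relation is a Volterra equation of the second kind with data holomorphic near $[t_1,\omega]$. So $Y\equiv0$. ∎

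**Proposition 4.5.** *On $\mathbb P^1$, take*
$$Q=\frac{1+\hbar^2}{4(1-x^2)},\qquad x=\cos\zeta .$$
*Let $p_0$ be the point $\zeta=1$, and let $p$ be any nearby point with $\zeta\notin\mathbb R$. Then $\Phi(p,\cdot)$ is singular at $t=-1$, which is not the integral of $\sigma$ along a path from $p$ to a transition point. Moreover, $\Phi(p,\cdot)$ has no continuation of log-algebraic type.*

*Proof.* Assumption 3.1 holds, with simple poles at $\pm1$ and a double pole at $\infty$. We have $\Sigma=\mathbb C/2\pi\mathbb Z$ and $\sigma=d\zeta$, with transition points $0$ and $\pi$. Every ray at $p_0$ is semi-stable. Since $\{x;\zeta\}=-1-\frac32\cot^2\zeta$, we find $q=3\hbar/(4\sin^2\zeta)$.

*An explicit solution.* Let $G={}_2F_1(-\frac12,\frac32;1;\cdot)$, and define a series $a(\zeta)$ by
$$\check a(\zeta,t)=G(y),\qquad y=y(\zeta,t)=\frac{1-e^{-2it}}{1-e^{2i\zeta}} .$$
Direct differentiation and the hypergeometric equation give
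$$\partial_\zeta(\partial_\zeta-\partial_t)\check a=\frac{y(y-1)G''+(2y-1)G'}{\sin^2\zeta}=\frac{3\check a}{4\sin^2\zeta}.$$
Together with $\check a(\zeta,0)=1$, this says that $\hbar a''-a'=qa$. Write $a_\pm=a(\pm1)$ and $a_p=a(\zeta)$. Then $\hat A=a_p/a_+$.

The function $G$ continues along all paths avoiding $0$ and $1$. Near $1$, its principal branch equals $\pi^{-1}G(1-y)\log(1-y)$ plus a holomorphic function [DLMF, 15.8.10]. For real $0<|t|<\pi$ we have $y\ne0$. We have $y=1$ exactly at the points $\omega\in-\zeta+\pi\mathbb Z$, and there $1-y(\zeta,\omega+s)=y(-\zeta,s)$. For real $\zeta$ and $t$, the point $y$ moves from $0$ to $1$ on a circle, so the principal branch is the relevant one.

It follows that $\check a_p$ is holomorphic along $(-\pi,\pi)$. The first singularities of $\check a_\pm$ on the two sides of $0$ are $\omega=\mp1$ and $\omega=\pm(\pi-1)$. At both, $\Delta_\omega a_\pm=a_\mp/\pi$. Lemma 4.4 now gives
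$$\Delta_{\pi-1}\frac{a_p}{a_+}=-\frac{a_pa_-}{\pi a_+^2},\qquad \Delta_1\frac{a_pa_-}{a_+^2}=\frac{a_p}{\pi a_+},\qquad \Delta_{-1}\frac{a_pa_-^n}{a_+^{n+1}}=-\frac{n+1}\pi\,\frac{a_pa_-^{n+1}}{a_+^{n+2}} .\tag{4.3}$$
The last identity with $n=0$ exhibits the singularity at $-1$. The integrals of $\sigma$ from $p$ to transition points form the set $-\zeta+\pi\mathbb Z$, which contains no real number.

*No log-algebraic continuation.* Suppose that $X'$ and $\Gamma'$ exist. Then $\check A$ also continues along all paths in $X'\setminus\Gamma'$.

The real line lifts to a curve $\beta:\mathbb R\to X'$ through the base point. Indeed, lifts can be prolonged through critical points, and a lift with no limit at a finite time would define a nonalgebraic singularity. The set $\beta^{-1}(\Gamma')$ is locally finite in $\mathbb R$.

Call a pair $(s,F)$ *good* if $\check F(\varpi-s)$ continues from a punctured neighbourhood of $\beta(s)$ along every path in $X'\setminus\Gamma'$. The pair $(0,\hat A)$ is good.

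Suppose that $(s,F)$ is good and $B=\Delta_\omega F\ne0$, with $\omega$ real. Continue along $\beta$, with small detours around $\Gamma'$, to a point near $\beta(s+\omega)$. One circuit around $\beta(s+\omega)$ adds $2\pi ij\,\check B(\varpi-s-\omega)$, where $j\ge1$ is the local degree of $\varpi$. This is nonzero, so $\beta(s+\omega)\in\Gamma'$. It is also a difference of two branches, so $(s+\omega,B)$ is good.

Apply the first two identities of (4.3) alternately, $m$ times each, and then the third $n$ times. We find that $m\pi-n\in\beta^{-1}(\Gamma')$ for all $m,n\ge1$. These numbers are dense in $\mathbb R$, which contradicts local finiteness. ∎

## References

[BS] T. Bridgeland, I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).

[C] *Geometric Convolution Product*, preprint, arXiv:2612.07845.

[CNP] B. Candelpergher, J.-C. Nosmas, F. Pham, *Approche de la résurgence*, Hermann, 1993.

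[DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 15.

[DLS] T. M. Dunster, D. A. Lutz, R. Schäfke, *Convergent Liouville–Green expansions for second-order linear differential equations, with an application to Bessel functions*, Proc. Roy. Soc. London A 440 (1993).

[E1] J. Écalle, *Cinq applications des fonctions résurgentes*, Prépubl. Math. Orsay, 1984.

[E2] J. Écalle, *Weighted products and parametric resurgence*, in Analyse algébrique des perturbations singulières I, Hermann, 1994.

[G] A. Getmanenko, *Shatalov–Sternin's construction of complex WKB solutions and the associated Riemann surface*, arXiv:0907.2934.

[GT] A. Getmanenko, D. Tamarkin, *Microlocal properties of sheaves and complex WKB*, arXiv:1111.6325.

[I] K. Iwaki, *Les Houches lectures on exact WKB analysis and Painlevé equations*, arXiv:2512.17599.

[KS] S. Kamimoto, D. Sauzin, *Iterated convolutions and endless Riemann surfaces*, arXiv:1610.05453.

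[LR] M. Loday-Richaud, *Divergent Series, Summability and Resurgence II*, Lecture Notes in Math. 2154, Springer, 2016.

[N] N. Nikolaev, *Geometry and resurgence of WKB solutions of Schrödinger equations*, arXiv:2410.17224, version of 22 October 2024.

[N2] N. Nikolaev, *Existence and uniqueness of exact WKB solutions for second-order singularly perturbed linear ODEs*, Comm. Math. Phys. 400 (2023).

[Ne] G. Nemes, *On the Borel summability of WKB solutions of certain Schrödinger-type differential equations*, arXiv:2004.13367.

[R] P. J. Rabier, *Ehresmann fibrations and Palais–Smale conditions for morphisms of Finsler manifolds*, Ann. of Math. 146 (1997).

[Sa] D. Sauzin, *Nonlinear analysis with resurgent functions*, Ann. Sci. Éc. Norm. Supér. 48 (2015).

[So] A. D. Sokal, *An improvement of Watson's theorem on Borel summability*, J. Math. Phys. 21 (1980).

[St] K. Strebel, *Quadratic Differentials*, Springer, 1984.

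[V] A. Voros, *The return of the quartic oscillator. The complex WKB method*, Ann. Inst. H. Poincaré A 39 (1983).
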